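\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\rk}{\operatorname{rk}}

\title[Classification of Bohr and weak topologies]{Topological classification of the Bohr topologies of abelian groups and the weak topologies of non-normable Fr\'echet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bohr topology of an abelian group $G$ is the weak topology generated by all characters of $G$; the resulting space is denoted by $G^\#$.

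Let $G$ and $H$ be infinite abelian groups. We prove that $G^\#$ and $H^\#$ are homeomorphic iff $G/A\cong H/B$ for some finitely generated subgroups $A$ and $B$ of the same rank. This settles van Douwen's homeomorphism problem for every pair of groups. For instance, $\ZZ^\#$ is homeomorphic neither to its square nor to $\QQ^\#$. We also describe all continuous maps $G^\#\to H^\#$, decide when $G^\#$ embeds into $H^\#$, and determine which subgroups are retracts. Not all of them are, which answers another question of van Douwen.

The classification has a linear counterpart: two non-normable Fr\'echet spaces are homeomorphic in their weak topologies iff they embed into one Fr\'echet space so that both quotients are isomorphic to $\IR^\NN$.
\end{abstract}

\maketitle

\section{Introduction}

How much algebraic structure can be recovered from a weak topology? For Banach and Fr\'echet spaces this has usually been examined one topological property at a time. All our vector spaces are real, and $E_w$ is the space $E$ with its weak topology. A Tychonoff space $X$ is {\em Ascoli} if all compact subsets of $C_k(X)$, the space of continuous functions with the compact-open topology, are evenly continuous. A Fr\'echet space is a {\em quojection} if all its quotients with a continuous norm are Banach spaces. Gabriyelyan, K\c{a}kol and Plebanek obtained the following result.

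\begin{theorem}[\cite{GKP}]
If $E$ is a quojection, then $E_w$ is Ascoli exactly when $E$ is finite-dimensional or isomorphic to $\IR^\NN$.
\end{theorem}

The weak topology of an abelian group $G$, called the {\em Bohr topology}, is generated by all homomorphisms from $G$ to $\TT=\IR/\ZZ$. We write $G^\#$ for $G$ with this topology. Properties of Ascoli type for Bohr topologies are studied in \cite{GR}. In both settings such properties single out only the smallest objects, and the basic question remains.

\begin{question}\label{q:main}
When are two abelian groups, or two Fr\'echet spaces, homeomorphic in their weak topologies?
\end{question}

For groups this goes back to van Douwen, who asked whether $G^\#$ and $H^\#$ are homeomorphic whenever $|G|=|H|$, see \cite{Comfort}. Counterexamples were found by Kunen \cite{Kunen} and by Dikranjan and Watson \cite{DW}; they are vector spaces over different finite fields. Further invariants, chiefly for groups of bounded exponent, are given in \cite{GK,LD}. In the other direction, Hart and Kunen \cite{HK} proved that infinite groups which are {\em almost isomorphic}, that is, have isomorphic subgroups of finite index, are homeomorphic. Comfort, Hern\'andez and Trigos-Arrieta \cite{CHT} proved that $\QQ^\#$ is homeomorphic to $(\ZZ\times\QQ/\ZZ)^\#$.

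To our knowledge it has remained open whether $\ZZ^\#$ is homeomorphic to $\QQ^\#$ or to its own square, and whether homeomorphic groups of bounded exponent are almost isomorphic; see \cite{Kunen,DS} for problems of this kind. Our main result answers Question \ref{q:main} for all abelian groups. A {\em lattice} in a locally compact abelian (LCA) group is a discrete subgroup with compact quotient, and $\rk$ denotes the torsion-free rank.

\begin{theorem}\label{t:main}
For infinite abelian groups $G$ and $H$ the following assertions are equivalent:
\begin{enumerate}
\item[{\rm (i)}] $G^\#$ and $H^\#$ are homeomorphic;
\item[{\rm (ii)}] some nonempty open subsets of $G^\#$ and $H^\#$ are homeomorphic;
\item[{\rm (iii)}] $G$ and $H$ are isomorphic to lattices in the same LCA group;
\item[{\rm (iv)}] there are finitely generated subgroups $A\subset G$ and $B\subset H$ such that $\rk A=\rk B$ and $G/A\cong H/B$.
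\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:groups}
{\rm (a)} The groups $\ZZ^n$, $\QQ^n$ $(n\geq1)$, $\ZZ^{(\NN)}$, $\QQ/\ZZ$ and $\ZZ(p^\infty)$ $(p$ prime$)$ are pairwise non-homeomorphic in their Bohr topologies.

{\rm (b)} Infinite abelian groups of bounded exponent are homeomorphic in their Bohr topologies if and only if they are almost isomorphic. In particular, $\ZZ(4)^{(\NN)}$ and $\ZZ(2)^{(\NN)}\times\ZZ(4)^{(\NN)}$ are not homeomorphic.
\end{corollary}

There is a similar criterion for embeddings.

\begin{theorem}\label{t:embed}
For infinite abelian groups $G$ and $H$ the following assertions are equivalent:
\begin{enumerate}
\item[{\rm (i)}] $G^\#$ is homeomorphic to a subspace of $H^\#$;
\item[{\rm (ii)}] there is a continuous injection $G^\#\to H^\#$;
\item[{\rm (iii)}] there are finitely generated subgroups $A\subset G$ and $B\subset H$ such that $\rk A\leq\rk B$ and $G/A$ is isomorphic to a subgroup of $H/B$.
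\end{enumerate}
\end{theorem}

Van Douwen \cite{vD} also asked whether every subgroup of $G^\#$ is a retract. Gladdines \cite{Glad} found a countable closed subset which is not a retract. Subgroups without a continuous cross section were found in \cite{CHT}, where the question itself is left open. We show that the two conditions coincide.

\begin{theorem}\label{t:retract}
For a subgroup $H$ of an abelian group $G$ the following assertions are equivalent:
\begin{enumerate}
\item[{\rm (i)}] $H^\#$ is a retract of $G^\#$;
\item[{\rm (ii)}] the quotient map $G^\#\to(G/H)^\#$ has a continuous right inverse;
\item[{\rm (iii)}] $H/B$ is a direct summand of $G/B$ for some finitely generated subgroup $B\subset H$.
\end{enumerate}
In particular, for $G=\ZZ(4)^{(\NN)}$ the subgroup $2G$ is not a retract of $G^\#$.
\end{theorem}

These results come from a description of all continuous maps. Call a continuous map $\psi:G^\#\to H^\#$ a {\em local homomorphism} if it is {\em additive on} some neighborhood $V$ of zero, meaning that $\psi(x+y)=\psi(x)+\psi(y)$ for $x,y\in V$. An example is the map of $\ZZ$ sending $n$ to the integer nearest to $n\sqrt2$.

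\begin{theorem}\label{t:maps}
A map $h:G^\#\to H^\#$ is continuous if and only if for every $x\in G$ there are finitely many local homomorphisms $\psi_1,\dots,\psi_k$ such that
\[
h(x+y)-h(x)\in\{\psi_1(y),\dots,\psi_k(y)\}
\]
for all $y$ in a neighborhood of zero.
\end{theorem}

The counterexamples of \cite{Kunen,DW} rest on partition theorems. We use instead the Haar measure on the dual of $H$. For a character $z$ of $H$, the function $z\circ h$ depends on countably many characters of $G$. For a random $z$ these avoid any prescribed countable set, apart from a fixed countable group. Together with the additivity of $z\mapsto z\circ h$, this forces second differences of $h$ to vanish.

We turn to Fr\'echet spaces. Banakh \cite{Banakh} raised Question \ref{q:main} for Banach spaces, and classified the weak topologies of normed spaces with separable dual up to sequential homeomorphism. For uniform homeomorphisms see \cite{MV}. It was recently shown that the weak topology of an infinite-dimensional Banach space is never homeomorphic to a function space with the pointwise topology \cite{KK,KM2}. We treat the non-normable case. The answer parallels Theorem \ref{t:main}(iii), with $\IR^\NN$ in the role of a compact group.

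\begin{theorem}\label{t:Frechet}
For non-normable Fr\'echet spaces $E$ and $F$ the following assertions are equivalent:
\begin{enumerate}
\item[{\rm (i)}] $E_w$ and $F_w$ are homeomorphic;
\item[{\rm (ii)}] there is a Fr\'echet space $L$ containing isomorphic copies of $E$ and $F$ such that $L/E\cong L/F\cong\IR^\NN$.
\end{enumerate}
\end{theorem}

Thus the non-isomorphic spaces $C^\infty[0,1]$ and $C^\infty[0,1]\times\IR^\NN$ are weakly homeomorphic. For the spaces considered in \cite{GKP} the criterion simplifies.

\begin{corollary}\label{c:quoj}
Non-normable quojections $E$ and $F$ are weakly homeomorphic if and only if $E\times\IR^\NN\cong F\times\IR^\NN$. Fr\'echet spaces $C_k(X)$ and $C_k(Y)$ over non-compact Tychonoff spaces are weakly homeomorphic if and only if they are isomorphic.
\end{corollary}

Sections \ref{s:maps} and \ref{s:class} deal with groups. Sections \ref{s:weak} and \ref{s:final} are independent of them.

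\section{Continuous maps between Bohr topologies. Proof of Theorem \ref{t:maps}}\label{s:maps}

For $t\in\TT$ let $|t|$ be its distance from zero. Let $\wh G$ be the compact group of all characters of $G$; it is metrizable if $G$ is countable. The sets
\[
[a;\delta]:=\{x\in G: |a_i(x)|<\delta \mbox{ for } i\leq n\},\qquad a\in\wh G^n,\ \delta>0,
\]
form a base at zero of the totally bounded Hausdorff group $G^\#$. Subgroups of $G^\#$ carry their own Bohr topology, and $(G\times H)^\#=G^\#\times H^\#$. For a subgroup $D\subset\wh G$, let $\sigma(D)$ be the topology on $G$ generated by $D$. By Kronecker's theorem, the evaluation map from $G$ to the dual of the discrete group $D$ has dense range. See \cite{HR} for duality theory.

We write $\partial_yf(x):=f(x+y)-f(x)$, and $\mu$ is the Haar probability measure on $\wh H$.

\begin{lemma}\label{l:Bessel}
Let $S\subset\wh H$ be a Borel set with $\mu(S)>0$. Then at most $4/\mu(S)$ elements $b\in H$ satisfy $|z(b)|\leq1/6$ for all $z\in S$.
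\end{lemma}

\begin{proof}
At each such $b$, the Fourier coefficient of the indicator of $S$ has real part at least $\mu(S)/2$. Apply Bessel's inequality.
\end{proof}

The next lemma uses the classical device of eliminating unknown functions by successive differences, familiar from the Darmois--Skitovich theorem.

\begin{lemma}\label{l:three}
Let $D_0,\dots,D_3$ be countable subgroups of $\wh G$ with $D_1\cap D_2=D_1\cap D_3=D_0$. Let $f_i:G\to\TT$ be $\sigma(D_i)$-continuous for $i=1,2,3$, and let $f_1=f_2-f_3$. Then for every nonempty open $O\subset G^\#$ there are $x\in O$ and a $\sigma(D_0)$-neighborhood $V$ of zero such that $|\partial_y\partial_{y'}f_1(x)|\leq1/6$ for all $y,y'\in V$.
\end{lemma}

\begin{proof}
Take a countable subgroup $D\supset D_1+D_2+D_3$ of $\wh G$, let $X$ be the compact metrizable dual of the discrete group $D$, and let $j:G\to X$ be the evaluation map. We choose $D$ so large that $j^{-1}(P_0)\subset O$ for a nonempty open $P_0\subset X$. The annihilators $N_i\subset X$ of the groups $D_i$ satisfy
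\[
N_0=N_1+N_2=N_1+N_3.
\]
For $i=1,2,3$, let $X_i$ be the set of $w\in X$ such that $f_i(x)$ has a limit $F_i(w)$ as $j(x)+N_i\to w+N_i$ in $X/N_i$. Then $X_i$ is a dense $G_\delta$-set containing $j(G)$, the function $F_i$ is continuous on $X_i$, and $F_i\circ j=f_i$ (see \cite[3.8]{Kechris}). Both $X_i$ and $F_i$ are $N_i$-invariant. Since $X\to X/N_i$ is open, $X_i$ contains every point of $X$ at which $F_i$ has a limit. By density, $F_1=F_2-F_3$ on $X_1\cap X_2\cap X_3$.

Let $\xi,\eta\in N_0$. Modulo $N_1$ they are congruent to some $\xi'\in N_2$ and $\eta'\in N_3$. So on a comeager set we have
\[
\partial_\xi\partial_\eta F_1=\partial_{\xi'}\partial_{\eta'}F_1=\partial_{\xi'}\partial_{\eta'}F_2-\partial_{\xi'}\partial_{\eta'}F_3=0 .
\]
By continuity,
\begin{equation}\label{e:par}
F_1(p)=F_1(p+\xi)+F_1(p+\eta)-F_1(p+\xi+\eta)
\end{equation}
whenever the four points lie in $X_1$.

By the Kuratowski--Ulam theorem \cite[8.41]{Kechris}, there is $w\in P_0$ such that $\{\xi\in N_0:w+\xi\in X_1\}$ is comeager in $N_0$. We claim that $w+N_0\subset X_1$. Given $q\in w+N_0$, we can choose $\xi,\eta\in N_0$ with $q+\xi,\,q+\eta,\,q+\xi+\eta\in X_1$. The right side of (\ref{e:par}) then has a limit as $p\to q$, and it equals $F_1(p)$ on a dense subset of $X_1$. As $F_1$ is continuous, it has a limit at $q$. So $q\in X_1$.

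The function $(p,s,t)\mapsto\partial_s\partial_tF_1(p)$ is continuous on its domain in $X^3$. By the claim and (\ref{e:par}), it is defined and vanishes on the compact set $\{w\}\times N_0\times N_0$. Hence its absolute value is at most $1/6$, where defined, on $P\times Q\times Q$, for an open $P$ with $w\in P\subset P_0$ and an open $N_0$-invariant $Q\supset N_0$. Take $x\in j^{-1}(P)$ and $V=j^{-1}(Q)$.
\end{proof}

\begin{proposition}\label{p:generic}
Let $h:G^\#\to H^\#$ be continuous. Then every nonempty open $O\subset G^\#$ contains a point $x$ such that $y\mapsto h(x+y)-h(x)$ is a local homomorphism.
\end{proposition}

\begin{proof}
We need $x\in O$ such that $\partial_y\partial_{y'}h(x)=0$ for all $y,y'$ near zero.

{\em Step 1. We may assume that $G$ and $H$ are countable.} Suppose that there is no such point. Fix $x\in O$ and $n\in\NN$. For each $a\in\wh G^n$ there are $y,y'\in[a;1/n]$ with $\partial_y\partial_{y'}h(x)\neq0$. The same pair serves all points near $a$. So, by compactness, the pairs can be taken from a finite set $\Phi(x,n)\subset G$. Choose a countable subgroup $G_1$ which meets $O$ and contains $\Phi(x,n)$ for all $x\in G_1\cap O$ and $n\in\NN$. Let $H_1$ be generated by $h(G_1)$. Since characters of $G_1$ extend to $G$, the restriction $h:G_1^\#\to H_1^\#$ is again a counterexample.

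{\em Step 2. A measurable choice of characters.} For $x\in G$ and $k,n\in\NN$, the set
\[
\{(z,a)\in\wh H\times\wh G^n: |z(\partial_yh(x))|\leq1/k\mbox{ for all }y\in[a;1/n]\}
\]
is compact and metrizable. So it contains the graph of a Borel map defined on its projection to $\wh H$ \cite[18.18]{Kechris}. Extend this map by zero to $\wh H$. The coordinates of all these maps generate a countable group $\mathcal A$ of Borel maps $\wh H\to\wh G$. Put $D(z):=\{\alpha(z):\alpha\in\mathcal A\}$. Given $z$, $x$ and $k$, the point $z$ lies in the above projection for large $n$, because $h$ is continuous. Therefore $z\circ h$ is $\sigma(D(z))$-continuous.

Each $\alpha\in\mathcal A$ has only countably many fibers of positive measure. Let $D_0$ be the countable group generated by all the corresponding values. If $a\in\wh G\setminus D_0$, then
\begin{equation}\label{e:null}
\{z:a\in D(z)+D_0\}=\bigcup_{\alpha\in\mathcal A,\ d\in D_0}\alpha^{-1}(a-d)\quad\mbox{is $\mu$-null.}
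\end{equation}

{\em Step 3. Conclusion.} Fix $u\in\wh H$ and put $D_1:=D(u)+D_0$. Since $D_1$ is countable and $\mu$ is invariant, (\ref{e:null}) shows that for almost every $v$ the groups $D_2:=D(u+v)+D_0$ and $D_3:=D(v)+D_0$ meet $D_1$ exactly in $D_0$. So Lemma \ref{l:three} applies to $u\circ h=(u+v)\circ h-v\circ h$.

Let $(V_m)$ be a countable base at zero for $\sigma(D_0)$. We have shown that the countably many closed sets
\[
\{u\in\wh H:|u(\partial_y\partial_{y'}h(x))|\leq1/6\mbox{ for all }y,y'\in V_m\},\qquad x\in O,\ m\in\NN,
\]
cover $\wh H$. One of them has positive measure. For the corresponding $x$ and $m$, the map $(y,y')\mapsto\partial_y\partial_{y'}h(x)$ takes finitely many values on $V_m\times V_m$, by Lemma \ref{l:Bessel}. It is continuous on $G^\#\times G^\#$ and vanishes at $(0,0)$. Hence it vanishes near $(0,0)$.
\end{proof}

Proposition \ref{p:generic} suffices for Theorems \ref{t:main} and \ref{t:embed}. To describe $h$ near a prescribed point we need one more lemma.

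\begin{lemma}\label{l:uniform}
Let $h:G^\#\to H^\#$ be continuous and $h(0)=0$. There are $n\in\NN$, an open neighborhood $U$ of zero in $G^\#$ and a nonempty open $W\subset\wh H$ with the following property. If $O_1,\dots,O_k\subset U$ are nonempty open sets, then for every $z$ in a dense subset of $W$ there is $a\in\wh G^n$ such that $|z\circ h|\leq1/12$ on $[a;2/n]$ and $[a;1/n]$ meets every $O_j$.
\end{lemma}

\begin{proof}
By Baire's theorem, for some $n$ the projection to $\wh H$ of the compact set
\[
K:=\{(z,a)\in\wh H\times\wh G^n:|z\circ h|\leq1/12\mbox{ on }[a;2/n]\}
\]
has nonempty interior. For a subgroup $M\subset\ZZ^n$ and $c\in\wh G^n$ put
\[
K(M,c):=\{(z,a)\in K:m\cdot a=m\cdot c\mbox{ for all }m\in M\},
\]
where $m\cdot a=\sum m_ia_i$. As $\ZZ^n$ is Noetherian, there is a maximal $M$ such that, for some $c$, the projection of $K(M,c)$ has nonempty interior $W$. Put $U:=[c;1/n]$.

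Given $O_1,\dots,O_k$, take a countable subgroup $D\subset\wh G$ such that each $O_j$ is a $\sigma(D)$-neighborhood of some point $x_j$. Let $m\in\ZZ^n\setminus M$ and $d\in D$. The set $\{(z,a)\in K(M,c):m\cdot a=d\}$ is empty or has the form $K(M+\ZZ m,c')$, so its projection is nowhere dense. Thus for a dense set of $z\in W$ there is $(z,a)\in K(M,c)$ such that $m\cdot a\in D$ only if $m\in M$. For such $a$, the formula
\[
d+m\cdot a\mapsto d(x_j)+(m\cdot c)(x_j)\qquad(d\in D,\ m\in\ZZ^n)
\]
gives a well-defined character of the group generated by $D$ and $a_1,\dots,a_n$. By Kronecker's theorem, there are points $x\in O_j$ with $a(x)$ arbitrarily close to $c(x_j)$. Since $x_j\in[c;1/n]$, some of them lie in $[a;1/n]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:maps}]
The condition is clearly sufficient. For the necessity we may assume that $x=0$ and $h(0)=0$. Take $n,U,W$ from Lemma \ref{l:uniform}. Call a local homomorphism $\psi$ a {\em slope on} a nonempty open set $O\subset U$ if there is a neighborhood $V$ of zero such that
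\begin{equation}\label{e:slope}
h(x+y)=h(x)+\psi(y)\qquad(x\in O,\ y\in V).
\end{equation}
We identify slopes that agree near zero. By Proposition \ref{p:generic}, the sets $O$ carrying a slope have dense union in $U$.

{\em Step 1. There are only finitely many slopes.} Let $\psi_1,\dots,\psi_k$ be different slopes on $O_1,\dots,O_k$. Take an open neighborhood $V$ of zero on which all of them are additive and satisfy (\ref{e:slope}). For $j\neq j'$ the closed set $\{\psi_j=\psi_{j'}\}$ has no interior point in $V$, since otherwise it would be a neighborhood of zero by additivity. Put $l:=n^n+1$. Avoiding finitely many nowhere dense sets at each step, choose $y_1,\dots,y_l$ near zero so that, for all $i>i'$, the point $y=y_i-y_{i'}$ lies in $V$ and $\psi_1(y),\dots,\psi_k(y)$ are distinct.

Let $z$ and $a$ be given by Lemma \ref{l:uniform}, and pick $x_j\in O_j\cap[a;1/n]$. By the pigeonhole principle some $y=y_i-y_{i'}$, $i>i'$, lies in $[a;1/n]$. Then
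\[
|z(\psi_j(y))|\leq|z(h(x_j+y))|+|z(h(x_j))|\leq1/6\qquad(j\leq k).
\]
So the closed sets $\{z:|z(\psi_j(y_i-y_{i'}))|\leq1/6\mbox{ for all }j\leq k\}$, $i>i'$, cover a dense subset of $W$, and hence cover $W$. Lemma \ref{l:Bessel} gives $k\leq4l^2/\mu(W)$.

{\em Step 2.} Now let $\psi_1,\dots,\psi_k$ be all the slopes, with $V$ as before. Apply Lemma \ref{l:uniform} to $h_j:=h-\psi_j$ to get $U_j$ and $W_j$. Put $U':=U\cap V\cap\bigcap_jU_j$. By Lemma \ref{l:Bessel}, the set
\[
\Phi:=\bigcup_{j\leq k}\{b\in H:|z(b)|\leq1/12\mbox{ for all }z\in W_j\}
\]
is finite. Suppose that $x\in U'$ lies in a set carrying the slope $\psi_j$. Then $h_j$ is constant near $x$. By the choice of $U_j$, we have $|z(h_j(x))|\leq1/12$ for a dense set of $z\in W_j$. So $h_j(x)\in\Phi$.

Such points $x$ are dense in $U'$, so the closed set $\bigcup_jh_j^{-1}(\Phi)$ contains $U'$. Removing from $U'$ the closed sets $h_j^{-1}(\Phi\setminus\{0\})$, we get a neighborhood of zero at each point of which some $h_j$ vanishes.
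\end{proof}

\section{Proofs of Theorems \ref{t:main}, \ref{t:embed} and \ref{t:retract}}\label{s:class}

The first lemma supplies the homeomorphisms. Part (a) is from \cite{vD}, part (b) is from \cite{CHT}, and (c) is close to the theorem of Hart and Kunen \cite{HK} quoted above. We include the short proofs.

\begin{lemma}\label{l:known}
Let $A$ be a finitely generated subgroup of rank $r$ of an abelian group $G$.
\begin{enumerate}
\item[{\rm (a)}] $G^\#$ has a base of clopen sets.
\item[{\rm (b)}] The quotient map $\pi:G^\#\to(G/A)^\#$ has a continuous right inverse.
\item[{\rm (c)}] If $G$ is infinite, then $G^\#$ is homeomorphic to $(\ZZ^r)^\#\times(G/A)^\#\times\NN$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\rho:\TT\to\QQ/\ZZ$ be an algebraic projection and $a\in\wh G$. If $0<s<t<1/2$, with $s$ irrational and $t$ rational, then the open set $\{|a|<t,\ |\rho\circ a|<s\}$ equals the closed set $\{|a|\leq t,\ |\rho\circ a|\leq s\}$.

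(b) Embed $A$ as a lattice in $M=\IR^r\times\TT^m$ for a suitable $m$. By divisibility, extend the embedding to a homomorphism $\rho:G\to M$. The induced homomorphism from $(G/A)^\#$ to the compact group $M/A$ is continuous. Take an open neighborhood $C$ of zero in $M$ on which $M\to M/A$ is injective. Each coset $y$ near zero in $(G/A)^\#$ contains a unique $s(y)$ with $\rho(s(y))\in C$, and $\rho\circ s$ is continuous.

Given $a\in\wh G$, extend $a|_A$ to a continuous character $\chi$ of $M$. Then $a=\chi\circ\rho+a'\circ\pi$ for a character $a'$ of $G/A$, so $a\circ s$ is continuous. Thus $\pi$ has a continuous right inverse near zero. By (a) and total boundedness, its translates give one on each member of a finite clopen partition of $(G/A)^\#$.

(c) If $s$ is given by (b), then $x\mapsto(x-s(\pi x),\pi x)$ is a homeomorphism of $G^\#$ onto $A^\#\times(G/A)^\#$. As $A$ is the product of $\ZZ^r$ and a finite group, it remains to show that $G^\#$ is homeomorphic to $G^\#\times\NN$.

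Embed a countably infinite subgroup of $G$ into a countable divisible group, and extend the embedding to $G$. This gives a countably infinite quotient $Q$ of $G$. The space $Q^\#$ has no isolated points. We build clopen partitions $\{C_i\}$ of $Q^\#$ and $\{(C_i+q_i)\times\{n_i\}\}$ of $Q^\#\times\NN$. At step $i$ take the first uncovered points $q\in Q$ and $(q',n_i)\in Q\times\NN$ in fixed enumerations, and put $q_i=q'-q$. Let $C_i$ be a clopen neighborhood of $q$, properly contained in the uncovered part of $Q$, such that $(C_i+q_i)\times\{n_i\}$ is uncovered too. The preimages of these partitions in $G^\#$ and $G^\#\times\NN$ are clopen partitions whose members are matched by translations.
\end{proof}

The next two lemmas turn local homomorphisms into algebraic information.

\begin{lemma}\label{l:graph}
Let $\psi:G^\#\to H^\#$ be a local homomorphism. There is an LCA group $L$ containing $G$ as a subgroup and $H$ as a lattice such that $x-\psi(x)\to0$ in $L$ as $x\to0$ in $G^\#$. If $\psi$ is injective near zero, then $G$ is discrete in $L$. If, in addition, $\psi$ maps neighborhoods of zero onto neighborhoods of zero, then $G$ is a lattice.
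\end{lemma}

\begin{proof}
Let $V$ run over the symmetric neighborhoods of zero on which $\psi$ is additive. The sets $\widetilde V:=\{(x,-\psi(x)):x\in V\}$ form a base at zero of a Hausdorff group topology on $G\times H$. They are totally bounded, because the sets $V$ are. Hence the completion $L$ of this group is locally compact. Identify $G$ and $H$ with the two factors. Then $x-\psi(x)\in\widetilde V$ for $x\in V$.

Since $\widetilde V\cap H=\{0\}$, the group $H$ is discrete. There is a finite $\Phi$ with $G=\Phi+V$. So $\Phi+\widetilde V+H$ is dense in $L$, and $L/H$ is compact. Likewise, $\widetilde V\cap G=\{0\}$ if $\psi$ is injective on $V$, and $L/G$ is compact if moreover finitely many translates of $\psi(V)$ cover $H$.
\end{proof}

\begin{lemma}\label{l:lattice}
Let $H$ be a lattice in an LCA group $L$, and let $L_0$ be an open compactly generated subgroup with $L_0+H=L$. Then $B:=H\cap L_0$ is finitely generated and $L/L_0=H/B$. Every discrete subgroup of $L_0$ is finitely generated and has rank at most $\rk B$.
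\end{lemma}

\begin{proof}
We have $L_0\cong\IR^a\times\ZZ^b\times C$ with $C$ compact \cite[9.8]{HR}. A discrete subgroup of $L_0$ meets $C$ in a finite group and projects onto a discrete subgroup of $\IR^{a+b}$. So it is finitely generated of rank at most $a+b$, with equality for lattices. Finally, $B$ is a lattice in $L_0$, since $L_0/B\cong L/H$.
\end{proof}

Note that the subgroup generated by any sufficiently large compact neighborhood of zero can serve as $L_0$.

\begin{proof}[Proof of Theorem \ref{t:main}]
(i)$\Rightarrow$(ii) is trivial, and (iv)$\Rightarrow$(i) follows from Lemma \ref{l:known}(c).

(ii)$\Rightarrow$(iii): Restrict the homeomorphism to a nonempty clopen subset $O$ of $G^\#$ and extend it by zero. Proposition \ref{p:generic}, applied to $O$, gives a local homomorphism satisfying all the conditions of Lemma \ref{l:graph}.

(iii)$\Rightarrow$(iv): Choose $L_0$ with $L_0+G=L_0+H=L$, and put $A:=G\cap L_0$ and $B:=H\cap L_0$. Apply Lemma \ref{l:lattice} to both lattices.
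\end{proof}

\begin{proof}[Proof of Corollary \ref{c:groups}]
(a) Condition (iv) of Theorem \ref{t:main} preserves the rank and finite generation. The groups $\QQ/\ZZ$ and $\ZZ(p^\infty)$ are isomorphic to their quotients by finite subgroups.

(b) If $G_0$ has finite index in $G$, then both are lattices in $G$. This gives the sufficiency. Conversely, a group $G$ of bounded exponent is a direct sum of finite cyclic groups. So each finitely generated subgroup $A$ lies in the sum of finitely many summands, and $G/A$ differs from $G$ in finitely many cyclic summands. Hence (iv) implies that $G$ and $H$ are almost isomorphic. By the uniqueness of the decomposition, it also preserves the property of having infinitely many summands $\ZZ(2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:embed}]
(i)$\Rightarrow$(ii) is trivial, and (iii)$\Rightarrow$(i) follows from Lemma \ref{l:known}(c). Assume (ii). By Proposition \ref{p:generic} and Lemma \ref{l:graph}, $G$ is a discrete subgroup of an LCA group $L$ in which $H$ is a lattice. Take $L_0$ and $B$ as in Lemma \ref{l:lattice}, and put $A:=G\cap L_0$. Then $A$ is finitely generated, $\rk A\leq\rk B$, and $G/A$ embeds into $L/L_0=H/B$.
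\end{proof}

\begin{proof}[Proof of Theorem \ref{t:retract}]
(i)$\Rightarrow$(iii): Apply Theorem \ref{t:maps} to a retraction at $x=0$. We get local homomorphisms $\psi_1,\dots,\psi_k$, additive on an open neighborhood $V$ of zero, such that the closed sets $\{y\in H:\psi_j(y)=y\}$ cover $V\cap H$. One of them has an interior point in $V\cap H$, relative to $H^\#$. By additivity, the corresponding $\psi=\psi_j$ is the identity near zero in $H^\#$.

Take $L$ from Lemma \ref{l:graph} and $L_0,B$ from Lemma \ref{l:lattice}. The homomorphism $\theta:G\to L/L_0=H/B$ satisfies $\theta(x)=\psi(x)+B$ near zero. So the difference between $\theta|_H$ and the quotient map $H\to H/B$ has open kernel in $H^\#$, and hence finite range. Enlarging $B$, we may assume that this difference is zero. Then $\theta$ induces a projection of $G/B$ onto $H/B$.

(iii)$\Rightarrow$(ii): If $G/B=H/B\oplus S/B$, then $G/H=S/B$. Apply Lemma \ref{l:known}(b) to $B\subset S$.

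(ii)$\Rightarrow$(i): If $s$ is the right inverse, then $x\mapsto x-s(x+H)+s(0)$ is a retraction.

Finally, let $G=\ZZ(4)^{(\NN)}$ and $H=2G$, and let $B\subset H$ be finite. If $H/B$ were a direct summand of $G/B$, then $H/B=(H/B)\cap2(G/B)=2(H/B)=0$. This is false.
\end{proof}

\section{On weakly continuous maps between Fr\'echet spaces}\label{s:weak}

In this section $E$ and $F$ are Fr\'echet spaces and $h:E_w\to F_w$ is continuous. Let $\Delta\subset F'$ be the polar of a neighborhood of zero, and let $Z$ be the Banach space with unit ball $\Delta$. Put $f_z:=z\circ h$. For $A\subset E'$ let $A_\perp$ be its annihilator in $E$.

The space $E_w$ is dense in $\IR^I$, where $I$ is a Hamel basis of $E'$. So, by Arhangel'skii's factorization theorem \cite[Section 0.2]{Arh}, every weakly continuous real function on $E$ is $\sigma(E,D)$-continuous for some subspace $D\subset E'$ of at most countable dimension.

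The next proposition dominates $h$ locally by finitely many linear maps. Baire category arguments for finite supports, as in its first step, are known from $C_p$-theory, see \cite{KM1,KK}. Step 4 is a generic version of the usual proof of the fundamental theorem of projective geometry.

\begin{proposition}\label{p:linear}
For every $x_0\in E$ there are a weakly open neighborhood $U$ of $x_0$, a constant $C$ and linear maps $S_1,\dots,S_n:Z\to E'$, $n\geq0$, such that
\begin{enumerate}
\item[{\rm (a)}] each $S_i$ is weak$^*$-to-weak$^*$ continuous on $\Delta$;
\item[{\rm (b)}] $|f_z(x)|\leq C\big(\|z\|+\sum_i|S_iz(x)|\big)$ for all $z\in Z$ and $x\in U$;
\item[{\rm (c)}] for every finite-dimensional $Q\subset E'$ there is $z\in\Delta$ such that $S_1z,\dots,S_nz$ are linearly independent modulo $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $x_0=0$, since by (a) a translation changes only $C$.

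{\em Step 1. Supports.} Given a continuous seminorm $p$ on $E$, let $Y\subset E'$ be the Banach space of $p$-bounded functionals. For a finite-dimensional subspace $A\subset Y$ put
\[
N(A):=A_\perp+\{p<1\}=\Big\{x:\max_{a\in A,\ \|a\|\leq1}|a(x)|<1\Big\}
\]
and $\beta(z,A):=\sup_{N(A)}|f_z|$. Call $A$ a {\em support} of $z$ if $\beta(z,A)<\infty$. We need three facts.

(S1) $\beta$ is homogeneous in $z$, and $\beta(z\pm z',A+A')\leq\beta(z,A)+\beta(z',A')$.

(S2) For finite-dimensional $Q\subset E'$ we have $N(A\cap Q)=N(A)+Q_\perp$. So, for any subspace $D\subset E'$, the set $N(A)$ is $\sigma(E,D)$-dense in $N(A\cap D)$. If $f_z$ is $\sigma(E,D)$-continuous, it follows that $\beta(z,A\cap D)=\beta(z,A)$.

(S3) Let $\dim A_j\leq d$ and let $z_j\to z$ weak$^*$ along an ultrafilter. Let $A=\lim A_j$ consist of the weak$^*$ limits of bounded families $a_j\in A_j$. Then $\dim A\leq d$, each $x\in N(A)$ lies in $N(A_j)$ for almost all $j$, and so $\beta(z,A)\leq\lim\beta(z_j,A_j)$. Indeed, linear independence is a weak$^*$ open condition, and a limit of functionals $a_j$ with $\|a_j\|\leq1\leq|a_j(x)|$ satisfies the same inequalities.

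For finite-dimensional $R\subset Y$, let $Z(R,m,c)$ be the set of $z\in Z$ such that $\beta(z,A)\leq c$ for some $A\supset R$ with $\dim A/R\leq m$. It is closed by (S3). Each $f_z$ is bounded on a weak neighborhood of zero. So the sets $Z(0,m,c)$ cover $Z$ when $m,c\in\NN$ and $p$ runs over a suitable countable family. By Baire's theorem, fix $p$ for which one of them has an interior point.

Let $n$ be the least $m$ for which some $Z(R,m,c)$ has an interior point. Replace $R$ by the corresponding support of that point and use (S1). We obtain $R$ and $c$ such that every $z\in Z$ has a support $A_z$ with
\[
A_z\supset R,\qquad\dim A_z/R\leq n,\qquad\beta(z,A_z)\leq c\|z\| .
\]
If $n=0$, take $U=N(R)$. So let $n\geq1$.

Call a support $A$ {\em admissible} if $A\supset R$ and $\dim A/R\leq n$. For a subspace $D\subset Y$ of at most countable dimension, call $z$ {\em $D$-generic} if $\dim(A+D)/D\geq n$ for every support $A$ of $z$. The $D$-generic points form a comeager set. Indeed, if finite-dimensional spaces $Q_j$ increase to $D$, the remaining points lie in the nowhere dense sets $Z(Q_j,n-1,k)$, $j,k\in\NN$.

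{\em Step 2. Uniqueness of supports.} Fix an $R$-generic $z_0$ of norm one. We claim that there is a finite-dimensional $R_1$, $R\subset R_1\subset Y$, such that
\begin{equation}\label{e:root}
A\supset R\ \mbox{ and }\ \beta(z_0,A)\leq c+1\quad\mbox{imply}\quad\dim(A\cap R_1)/R\geq n .
\end{equation}
Take an increasing sequence of finite-dimensional spaces $Q_j$, $R\subset Q_j\subset E'$, such that $f_{z_0}$ is $\sigma(E,\bigcup Q_j)$-continuous. Suppose that for each $j$ some $A_j$ violates (\ref{e:root}) with $R_1=Q_j\cap Y$. Let $B=\lim(A_j\cap Q_j)$ along a free ultrafilter. Then $B\supset R$ and $\dim B/R<n$. By (S2) and (S3), each $x\in N(B)$ lies in $N(A_j)+(Q_j)_\perp$ for infinitely many $j$. So $|f_{z_0}(x)|\leq c+1$. Thus $B$ is a support of $z_0$, a contradiction.

Let $\Omega$ be the comeager set of $z$ such that $z+kz_0$ is $R_1$-generic for all integers $k\geq0$. Let $A$ be an admissible support of $z\in\Omega$, and put $A':=A_{z+kz_0}$. For large $k$, (S1) gives
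\[
\beta(z_0,A+A')\leq\big(\beta(z,A)+c\|z\|+ck\big)/k\leq c+1 .
\]
So (\ref{e:root}) yields $\dim(A+A'+R_1)/R_1\leq2n-n=n$. Both $A$ and $A'$ have dimension $n$ modulo $R_1$. Hence $A+R_1=A'+R_1$ for all large $k$, and $A+R_1$ does not depend on the choice of $A$.

Fix a weak$^*$ continuous projection $P$ of $Y$ with kernel $R_1$. For $z\in\Omega$, the $n$-dimensional space $\Lambda(z):=P(A)$ is the same for all admissible supports $A$ of $z$.

{\em Step 3. For every $u\in\Omega$, the following holds for comeager many $v$:}
\begin{equation}\label{e:tri}
\begin{gathered}
v,\,u+v\in\Omega,\\
\Lambda(u)\oplus\Lambda(v)=\Lambda(u)\oplus\Lambda(u+v)=\Lambda(v)\oplus\Lambda(u+v).
\end{gathered}
\end{equation}
Take $D'\supset R_1$ of at most countable dimension such that $f_u$ is $\sigma(E,D')$-continuous, and put $D:=D'\cap Y$. Let $v,u+v\in\Omega$ be $D$-generic. By (S1) and (S2), $B:=(A_v+A_{u+v})\cap D$ is a support of $u$. By genericity $\dim B/R\leq2n-n$, so $B$ is admissible. Thus $\Lambda(u)=P(B)$ lies both in $D$ and in $\Lambda(v)+\Lambda(u+v)$. The spaces $\Lambda(v)$ and $\Lambda(u+v)$ meet $D$ only in zero. Counting dimensions gives (\ref{e:tri}).

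{\em Step 4. Additivity.} Fix $e\in\Omega$, and let $\Omega_1$ be the comeager set of $v$ for which the pair $(e,v)$ satisfies (\ref{e:tri}). For $a\in\Lambda(e)$ and $v\in\Omega_1$, let $t(v)=t_a(v)$ be the unique element of $\Lambda(v)$ with $a+t(v)\in\Lambda(e+v)$. The map $a\mapsto t_a(v)$ is a linear isomorphism of $\Lambda(e)$ onto $\Lambda(v)$.

Fix $a\in\Lambda(e)$ and $u\in\Omega_1$. Put $V:=\Lambda(e)\oplus\Lambda(u)$, so that $V\supset\Lambda(e+u)$. For comeager many $v$ we have $\Lambda(v)\cap V=0$, and (\ref{e:tri}) holds for the pairs
\[
(e,v),\quad(u,v),\quad(u,e+v),\quad(e,u+v),\quad(e+u,v).
\]
For such $v$ put $b:=t(v)$ and $W:=\Lambda(e+u+v)$. The last four pairs give, in this order, elements $d,d'\in\Lambda(u)$, $a'\in\Lambda(e)$ and $d''\in\Lambda(e+u)$ with
\[
b+d\in\Lambda(u+v),\qquad a+b+d'\in W,\qquad a'+b+d\in W,\qquad b+d''\in W .
\]
The space $V+W=V+\Lambda(v)$ has dimension $3n$, so $V\cap W=0$. Hence $a+d'=a'+d=d''$. It follows that $a'=a$ and $a+d\in\Lambda(e+u)$. So $d=t(u)$, and
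\[
t(u+v)=b+d=t(u)+t(v).
\]

Every $z\in Z$ is a sum of two elements of $\Omega_1$. Therefore $t(z+v)-t(v)$ has a constant value $Sz$ for comeager many $v$. The map $S:Z\to Y$ is additive and extends $t$.

{\em Step 5. Continuity.} Let $v_j,v\in\Omega_1$, where $(v_j)$ and $(Sv_j)$ are bounded and $v_j\to v$ weak$^*$ along an ultrafilter. We claim that the weak$^*$ limit $b$ of $(Sv_j)$ is $Sv$. By (S3), $A:=\lim A_{v_j}$ is an admissible support of $v$. Comparing dimensions, we get $\lim(A_{v_j}+R_1)=A+R_1$. So $b=Pb\in\Lambda(v)$. In the same way $a+b\in\Lambda(e+v)$. This proves the claim.

In particular, the sets $\{v\in\Omega_1:\|Sv\|\leq k\}$ are relatively closed in $\Omega_1$. By Baire's theorem, $S$ is bounded on the intersection of $\Omega_1$ with some ball. Every small $z$ is a difference of two points of that intersection. So $S$ is bounded near zero, and hence it is a bounded linear operator. Since $\Omega_1$ is norm dense, the claim now shows that $S$ is weak$^*$ continuous on bounded sets.

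{\em Step 6. Conclusion.} Let $S_1,\dots,S_n$ be the operators corresponding to a basis of $\Lambda(e)$. Then (a) holds, and $S_1v,\dots,S_nv$ is a basis of $\Lambda(v)$ for $v\in\Omega_1$. For (c), normalize an $(R_1+(Q\cap Y))$-generic point of $\Omega_1$.

Fix $v_0\in\Omega_1$ and a basis $(r_l)$ of $R_1$. The functionals $r_l,S_iv$ are uniformly linearly independent for $v$ near $v_0$, and their span contains $A_v$ if $v\in\Omega_1$. So there are $\gamma,\delta,c_1>0$ such that
\[
\|v-v_0\|<\delta,\quad\max_l|r_l(x)|<2\gamma,\quad\max_i|S_iv(x)|<2\gamma\quad\mbox{imply}\quad|f_v(x)|\leq c_1 .
\]
This holds first for $v\in\Omega_1$, and then for all $v$ by density. Put
\[
U:=\{x:\max_l|r_l(x)|<\gamma,\ \max_i|S_iv_0(x)|<\gamma\}.
\]
If $x\in U$, $\|z\|<\delta$ and $\max_i|S_iz(x)|<\gamma$, then $|f_z(x)|=|f_{v_0+z}(x)-f_{v_0}(x)|\leq2c_1$. Homogeneity in $z$ gives (b).
\end{proof}

\begin{corollary}\label{c:coeff}
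In Proposition \ref{p:linear} there is a map $\lambda:U\to[-C,C]^n$ such that
\begin{equation}\label{e:rep}
\Big|f_z(x)-\sum_i\lambda_i(x)S_iz(x)\Big|\leq C\|z\|\qquad(z\in Z,\ x\in U).
\end{equation}
Every nonempty weakly open $U_0\subset U$ has nonempty weakly open subsets on which the oscillation of $\lambda$ is arbitrarily small.
\end{corollary}

\begin{proof}
For fixed $x\in U$, the functional $(z,S_1z(x),\dots,S_nz(x))\mapsto f_z(x)$ has norm at most $C$ on a subspace of $Z\oplus_1\ell_1^n$. A Hahn--Banach extension gives (\ref{e:rep}).

Let $U_0\supset x'+Q_\perp$ with $Q$ finite-dimensional. Using (c) repeatedly, choose $z_1,\dots,z_n\in\Delta$ so that the $n^2$ functionals $S_iz_j$ are independent modulo $Q$. For any $t>0$ there is then $x_t\in U_0$ with $S_iz_j(x_t)=t\delta_{ij}$. By (\ref{e:rep}) and weak continuity, $|t\lambda_j(x)-f_{z_j}(x_t)|\leq C+1$ for all $j$ and all $x$ in a weak neighborhood of $x_t$. Take $t$ large.
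\end{proof}

\section{Proof of Theorem \ref{t:Frechet} and open questions}\label{s:final}

\begin{proof}[Proof of Theorem \ref{t:Frechet}]
(ii)$\Rightarrow$(i): Let $q:L\to\IR^\NN$ be a continuous linear surjection of a Fr\'echet space. By the Bartle--Graves--Michael theorem \cite[II.7]{BP}, it has a continuous right inverse $s$. Since $\IR^\NN$ carries its weak topology, $x\mapsto(x-s(qx),qx)$ is a homeomorphism of $L_w$ onto $(\ker q)_w\times\IR^\NN$. So (ii) implies that $E_w\times\IR^\NN$ and $F_w\times\IR^\NN$ are homeomorphic.

By Eidelheit's theorem, every non-normable Fr\'echet space has a quotient isomorphic to $\IR^\NN$ \cite[Section 2.6]{PB}. Hence $E_w$ has $\IR^\NN$ as a topological factor, and so $E_w$ is homeomorphic to $E_w\times\IR^\NN$. The same holds for $F$.

(i)$\Rightarrow$(ii): Let $h:E_w\to F_w$ be a homeomorphism. Let $\Gamma_k\subset E'$ and $\Delta_k\subset F'$ be the polars of decreasing bases at zero. By Corollary \ref{c:coeff}, we can choose inductively nonempty weakly open sets $U_1\supset U_2\supset\cdots$ in $E$ such that, for every $k$:
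\begin{itemize}
\item a representation (\ref{e:rep}) holds for $(h,\Delta_k)$ on $U_k$, and for $(h^{-1},\Gamma_k)$ on $h(U_k)$;
\item the oscillations of their coefficients on $U_j$ and $h(U_j)$, respectively, tend to zero as $j\to\infty$.
\end{itemize}
Call $\varphi:E\to\IR$ {\em negligible} if there are finitely many $a_i\in E'$ and $z_i\in F'$ such that, for every $\eps>0$, the function
\[
|\varphi|-\eps\sum_i\big(|a_i|+|z_i\circ h|\big)
\]
is bounded above on some $U_j$. Consider the linear space
\[
M:=\{(a,z)\in E'\times F':a-z\circ h\mbox{ is negligible}\}.
\]
Its definition is symmetric in $E$ and $F$.

\medskip
{\bf Claim 1}. {\em $M$ contains weak$^*$ compact absolutely convex sets $\Gamma_k^*$ and $\Delta_k^*$ which project onto $\Gamma_k$ and $\Delta_k$, respectively.}

In the representation for $(h,\Delta_k)$, the sets $\lambda_i(U_j)$ shrink to a number $\lambda_i^*$ as $j\to\infty$. Put $S:=\sum\lambda_i^*S_i$. By (\ref{e:rep}), $Sz-z\circ h$ is negligible for $z\in\Delta_k$. By Proposition \ref{p:linear}(a), the set $\Delta_k^*:=\{(Sz,z):z\in\Delta_k\}$ is compact. The set $\Gamma_k^*$ is obtained symmetrically.

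\medskip
{\bf Claim 2}. {\em $M\cap(E'\times0)$ and $M\cap(0\times F')$ have at most countable dimension.}

Choose points $x_j$ and finite-dimensional $Q_j\subset E'$ with $x_j+(Q_j)_\perp\subset U_j$. Put $D:=\sum_jQ_j$. Let $a\in E'$ be negligible. By Proposition \ref{p:linear}(b), we may drop the terms $|z_i\circ h|$ after adding further functionals $a_i$. Given $\eps>0$, let $x$ tend to infinity along lines in $x_j+(Q_j)_\perp$, for a suitable $j$. We get $|a|\leq\eps\sum|a_i|$ on $(Q_j)_\perp$. By the Hahn--Banach theorem, $a\in\sum_i[-\eps,\eps]a_i+D$. The finitely many $a_i$ do not depend on $\eps$, so $a\in D$. The second assertion is symmetric.

\medskip
Let $L$ be the Hausdorff completion of $E\times F$ with respect to the seminorms
\[
\|(x,y)\|_k:=\sup\{|a(x)+z(y)|:(a,z)\in\Gamma_k^*\cup\Delta_k^*\}.
\]
It is a Fr\'echet space. By Claim 1 and the bipolar theorem, $L'$ is the span of the sets $\Gamma_k^*$ and $\Delta_k^*$. So $L'\subset M$. Weak$^*$ compact subsets of $E'$ and $F'$ are equicontinuous. Hence, by Claim 1, these seminorms induce the original topologies on $E$ and $F$, which are therefore closed subspaces of $L$.

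By Claim 2, the duals of $L/E$ and $L/F$ have at most countable dimension. In a Fr\'echet space with such a dual, the polars of neighborhoods of zero are finite-dimensional. So the space carries its weak topology and is isomorphic to $\IR^m$ or $\IR^\NN$. Thus $L\times\IR^\NN$ satisfies (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:quoj}]
The sufficiency is clear from Theorem \ref{t:Frechet}. For the necessity it is enough to recall why a continuous linear surjection $q:L\to\IR^\NN$ splits when $L$ is a Fr\'echet space and the kernel $E$ is a quojection.

Let $p$ be a continuous seminorm on $L$. Then $E/(E\cap\ker p)$ is a Banach space, and its norm is dominated on $E$ by a continuous seminorm $p'\geq p$ on $L$. Since $q$ is open, for all large $n$ the unit vector $e_n$ has preimages $y_j$ with $p'(y_j)\to0$. The sequence $(y_j-y_1)$ converges in this Banach space to the class of some $x\in E$. So $y_1+x$ is a preimage of $e_n$ on which $p$ vanishes. By diagonalization there are preimages $v_n$ of $e_n$ such that each continuous seminorm vanishes on almost all $v_n$. Then $(t_n)\mapsto\sum t_nv_n$ is a continuous linear right inverse of $q$.

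A Fr\'echet space $C_k(X)$ is a quojection (see \cite{GKP}), and it has no continuous norm if $X$ is not compact. By the Bessaga--Pe\l czy\'nski theorem \cite[Section 2.6]{PB}, it then contains a complemented copy of $\IR^\NN$. So $C_k(X)\cong C_k(X)\times\IR^\NN$.
\end{proof}

Two problems suggest themselves. For an LCA group $G$, let $G^+$ be $G$ with the weak topology generated by its continuous characters. Lattices in the same LCA group have locally isomorphic duals, so Theorem \ref{t:main} leads to the following.

\begin{question}
Let $G$ and $H$ be LCA groups. Are $G^+$ and $H^+$ homeomorphic exactly when $G$ and $H$ are homeomorphic and their dual groups are locally isomorphic?
\end{question}

We have no linear counterpart of Theorem \ref{t:embed}.

\begin{question}
For which non-normable Fr\'echet spaces $E$ and $F$ is $E_w$ homeomorphic to a subspace of $F_w$?
\end{question}

\end{document}
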